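\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\Pr{\mbox{{\bf Pr}}}
\def\E{{\bf E}}
\def\Ent{{\bf H}}
\def\whp{{\bf whp}}
\def\e{\varepsilon}
\def\cU{{\cal U}}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\emb}{emb}

\title{On sharp thresholds for spanning subgraphs\\ of random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a $k$-uniform hypergraph with at most $n$ vertices. Its \emph{expectation threshold} $p_E$ is the least $p$ for which every subgraph of $F$ has at least one copy, on average, in the random hypergraph $H_{n,p}^{(k)}$. For tight Hamilton cycles, powers of Hamilton cycles and certain regular graphs, $p_E$ is known to be the sharp threshold for the appearance of $F$.

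We prove that $p_E$ is the sharp threshold for every $F$ of bounded degree that satisfies one isoperimetric inequality. This includes every $d$-regular graph in which more than $d$ edges leave each set of between $2$ and $(\log\log n)^3$ vertices, whatever its automorphism group. The same argument shows that a $q$-spread family of $\ell$-sets has threshold at most $eq\log(6\ell)$. This improves the constant in the fractional Kahn--Kalai theorem to within a factor $e$ of the best possible.
\end{abstract}

\section{Introduction}

Fix $k\ge2$. A \emph{$k$-graph} is a $k$-uniform hypergraph. We identify a $k$-graph $J$ with its set of edges, and write $|J|$, $v(J)$ and $\kappa(J)$ for its numbers of edges, non-isolated vertices and components. The random $k$-graph $H_{n,p}^{(k)}$ contains each $k$-subset of $[n]$ with probability $p$, independently, and $G_{n,p}=H_{n,p}^{(2)}$. We write \whp\ for ``with probability $1-o(1)$ as $n\to\infty$''.

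Let $N(J)$ be the number of copies of $J$ in the complete $k$-graph on $[n]$. The \emph{expectation threshold} of a $k$-graph $F=F(n)$ with $v(F)\le n$ is
\[
p_E=p_E(F)=\max_{\emptyset\ne J\subseteq F}N(J)^{-1/|J|}.
\]
Kahn and Kalai~\cite{KK} conjectured that for graphs the threshold for containing $F$ is $O(p_E\log n)$, and a proof was given recently in~\cite{OAI}. Sometimes a logarithmic factor is needed, as for Hamilton cycles in graphs or for clique factors~\cite{JKV}. We are interested in the opposite situation, where not even a constant factor is lost. Call $p^*$ a \emph{sharp threshold} for $F$ if for each fixed $\e>0$, \whp\ $H_{n,p}^{(k)}$ contains no copy of $F$ when $p\le(1-\e)p^*$, and \whp\ it contains one when $p\ge(1+\e)p^*$.

\begin{theorem}[\cite{DF,NS}]\label{thm:tight}
For $k\ge3$, the tight Hamilton cycle has sharp threshold $e/n$.
\end{theorem}
\noindent
Dudek and Frieze~\cite{DF} proved this for $k\ge4$ by a second moment calculation, in which the overlap of two copies is classified by its numbers of edges and components. Dudek, English and Frieze~\cite{DEF} used the same calculation to find the sharp threshold $e^2/n$ for rainbow tight cycles with $n$ colors. Narayanan and Schacht~\cite{NS} dealt with $k=3$ and with the other nonlinear cycles.

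\begin{theorem}[\cite{MPPS,Z}]\label{thm:powers}
For $r\ge2$, the $r$th power of the Hamilton cycle has sharp threshold $(e/n)^{1/r}$ in $G_{n,p}$.
\end{theorem}
\noindent
The hardest case, $r=2$, was conjectured by Kahn, Narayanan and Park~\cite{KNP} and proved by Zhukovskii~\cite{Z}. There the second moment exceeds the square of the first by a factor $\exp(n^{\Omega(1)})$.

For general regular graphs the order of the threshold is known under a natural condition. The following result of Chen, Han and Luo and of Zhukovskii goes beyond earlier work of Riordan~\cite{R}.

\begin{theorem}[\cite{CHL,Z}]\label{thm:order}
Fix $d\ge3$. Let $F$ be a $d$-regular graph on $n$ vertices such that at least $d+1$ edges leave every vertex set $U$ with $2\le|U|\le n-2$. Then the threshold for $F$ in $G_{n,p}$ has order $n^{-2/d}$.
\end{theorem}
\noindent
Zhukovskii~\cite{Z} also found the constant factor under stronger hypotheses, which hold for almost all $d$-regular graphs. This leaves the problem of finding the sharp threshold for all graphs in Theorem~\ref{thm:order}, and more generally of giving a structural condition under which $p_E$ is sharp.

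Our main result gives such a condition and solves the first problem. For $J\subseteq F$, a \emph{boundary vertex} of $J$ is a vertex of $J$ that lies in an edge of $F\setminus J$. Let $\partial(J)$ be the number of boundary vertices.

\begin{theorem}\label{thm1}
Fix $k\ge2$, $\Delta\ge1$ and $c>0$, and let $L=L(n)$ satisfy $L/(\log\log n)^2\to\infty$. Let $F$ be a nonempty $k$-graph with at most $n$ vertices and maximum degree at most $\Delta$, and put $\alpha=v(F)/|F|$. Suppose that every nonempty connected $J\subseteq F$ satisfies
\begin{equation}\label{iso}
v(J)-\alpha|J|\ \ge\ 1+c\,(1+\partial(J))-\frac{|J|}{L}.
\end{equation}
Then $p_E(F)$ is a sharp threshold for $F$.
\end{theorem}
\noindent
For regular $F$, only very small subgraphs need to be checked.

\begin{corollary}\label{cor}
Fix $k\ge2$ and $d$, and let $L/(\log\log n)^2\to\infty$. Let $F$ be a $d$-regular $k$-graph with at most $n$ vertices. Suppose that $|J|/(v(J)-1)<d/k$ for every nonempty $J\subseteq F$ with $v(J)\le L$. Then $p_E(F)$ is a sharp threshold for $F$.
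\end{corollary}
\noindent
When $k=2$, the hypothesis says that at least $d+1$ edges leave every set $U$ with $2\le|U|\le L$. Thus the corollary covers every graph in Theorem~\ref{thm:order}. It makes no assumption about automorphisms, and $F$ need not be connected. It also covers the structures in Theorems~\ref{thm:tight} and~\ref{thm:powers}.

For a further example, take a connected vertex-transitive graph of degree $d\ge3$ that contains no $K_d$. In such a graph every edge cut of size at most $d$ isolates a vertex~\cite{Meng}. So every such graph on $n$ vertices has sharp threshold $p_E$. We deduce the corollary in Appendix~\ref{app:reg}, and in Appendix~\ref{app:value} we give a condition under which $p_E=(1+o(1))(e/n)^\alpha$.

The method also applies to arbitrary set systems. Let $X_p$ be the random subset of a finite set $X$ that contains each element independently with probability $p$. A random set $T\subseteq X$ is \emph{$q$-spread} if $\Pr(A\subseteq T)\le q^{|A|}$ for all $A\subseteq X$. Frankston, Kahn, Narayanan and Park, building on~\cite{ALWZ}, proved the following.

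\begin{theorem}[\cite{FKNP}]\label{thm:fknp}
There is a constant $C$ with the following property. Let $\cU$ be an increasing family of subsets of $X$, and let $T$ be a $q$-spread random member of $\cU$ with $|T|\le\ell$, where $\ell\ge2$. If $p\ge Cq\log\ell$, then $\Pr(X_p\in\cU)\ge1/2$.
\end{theorem}
\noindent
The best constant we know of for large $\ell$ is about $3.998/\log2$, or $5.77$. It is due to Tran and Vu~\cite{TV}; see also Park and Vondr\'ak~\cite{PV}. (Their bounds hold under the weaker hypothesis of Park and Pham~\cite{PP}.) We lower it to $e$.

\begin{theorem}\label{thm2}
Let $\cU$ and $T$ be as in Theorem~\ref{thm:fknp}. Then for all $0<p<1$,
\[
\Pr(X_p\notin\cU)\le3\ell\exp\left(-\frac{p}{eq}\right).
\]
\end{theorem}
\noindent
If $\cU$ consists of the sets that meet each of $\ell$ disjoint blocks of size $1/q$, where $\ell\to\infty$ and $q\log\ell\to0$, then the threshold is $(1+o(1))q\log\ell$. So the best constant lies between $1$ and $e$. We expect it to be $1$, but have not been able to prove this.

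The proof of Theorem~\ref{thm1} includes a count similar to the overlap calculation of~\cite{DF,DEF}. As in the planting argument of Mossel, Niles-Weed, Sun and Zadik~\cite{MNSZ}, we read the second moment as a measure of how visible a planted copy is. As in~\cite{ALWZ,FKNP,PP}, we plant only a fragment that completes the random set to a copy. The new step is to choose the fragment so as to minimize a relative entropy. Then the random set of edges at which this entropy is being lost contains the fragment. This takes the place of the observation in~\cite{PP} that a minimum fragment lies in every copy that it creates. It lets us repeat the overlap calculation at each $p$ with the whole random set, so that no density is spent on separate rounds of exposure.

\medskip

{\bf Some notation:} Logarithms are to base $e$, and $\Ent$ denotes Shannon entropy. The law of $X_p$ is $\mu_p$, and $z-x$ means $z\setminus\{x\}$. We write $(n)_v=n(n-1)\cdots(n-v+1)$. Constants in $O(\cdot)$ may depend on $k,\Delta,c,\e$. We will use the following case of Jensen's inequality: if $R$ is a random subset of a finite set $A$ and $t>0$, then
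\begin{equation}\label{gibbs}
\Ent(R)+\E|R|\log t\ \le\ \log\sum_{s\subseteq A}t^{|s|}\ \le\ t|A|.
\end{equation}

\section{Proof of Theorem~\ref{thm1}}

The proof has four parts. The first concerns an arbitrary increasing family and will be used again for Theorem~\ref{thm2}.

\medskip

\textbf{Part 1: the least visible completion}

\medskip

Let $\cU$ be an increasing family of subsets of $X$, let $T$ be a random member of $\cU$, and put $\sigma(A)=\Pr(A\subseteq T)$. Fix $0<a\le1$. For $0<p<1$, a \emph{$p$-pair} is a random pair $(W,S)$ of disjoint subsets of $X$ such that $W$ has law $\mu_p$, the set $Z=W\cup S$ always lies in $\cU$, and
\begin{equation}\label{pair}
\Pr(A\subseteq S\mid W=w)\le\sigma(A)\qquad\text{for all }A,w\subseteq X.
\end{equation}
For example, we may take $W$ independent of $T$ and $S=T\setminus W$.

Let $f(z)=\Pr(Z=z)/\mu_p(z)$. The \emph{cost} of the pair is
\[
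\E\log f(Z)+a\,\E|S|.
\]
Both terms are nonnegative. The laws of $p$-pairs form a compact set on which the cost is continuous. Let $\Phi(p)$ be the minimum cost, and call a pair that attains it \emph{optimal}. For $z$ with $f(z)>0$, let
\[
A(z)=\{x\in z:\ f(z-x)=0\ \text{ or }\ f(z-x)\ge e^af(z)\}.
\]
Finally, let $\phi(r)=r\log r-r+1$. This function is nonnegative, it increases on $[1,\infty)$, and $\phi(0)=\phi(e)=1$.

\begin{lemma}\label{lem:phi}
Let $(W,S)$ be an optimal $p$-pair, and let $T'$ be an independent copy of $T$.
\begin{enumerate}[(i)]
\item $\Pr(X_p\notin\cU)\le\Phi(p)\le a\,\E|T|+\log\E\,p^{-|T\cap T'|}$.
\item $S\subseteq A(Z)$ with probability one.
\item $\Phi(p)\le\Ent(S\mid Z)+\E\log\left(\sigma(S)(e^a/p)^{|S|}\right)$.
\item $\Phi$ is nonincreasing. If it is differentiable at $p$, then $\Phi'(p)\le-\phi(e^a)\,\E|A(Z)|/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Jensen's inequality,
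\[
\E\log f(Z)\ge-\log\E(1/f(Z))\ge-\log\mu_p(\cU)\ge1-\mu_p(\cU).
\]
For the upper bound use the pair $(W,T\setminus W)$. Its density is $f(z)=\E(1_{T\subseteq z}\,p^{-|T|})$, so
\[
\E\log f(Z)\le\log\sum_z\mu_p(z)f(z)^2=\log\E\,p^{-|T\cap T'|}.
\]

(ii) Suppose that $(w,s)$ has positive probability, that $z=w\cup s$, and that $0<f(z-x)<e^af(z)$ for some $x\in s$. Then $z-x\in\cU$. Moving a small amount $\delta$ of probability from $(w,s)$ to $(w,s-x)$ preserves~\eqref{pair} and so gives another $p$-pair. The cost changes by
\[
\delta\,(\log f(z-x)-\log f(z)-a)+O(\delta^2).
\]
This is negative for small $\delta$, contrary to optimality.

(iii) For $s\subseteq z$, condition~\eqref{pair} gives
\[
\Pr(Z=z,\,S=s)\le\mu_p(z\setminus s)\sigma(s)\le\mu_p(z)\sigma(s)p^{-|s|}.
\]
Thus $f(z)\Pr(S=s\mid Z=z)\le\sigma(s)p^{-|s|}$. Take logarithms and then expectations, and add $a\,\E|S|$.

(iv) Let $0<\delta<1-p$, and let $V$ be an independent set with law $\mu_{\delta/(1-p)}$. Then $(W\cup V,S\setminus V)$ is a $(p+\delta)$-pair. Given $W\cup V=z$, the set $W$ is distributed as the set $z^-$ obtained from $z$ by deleting each element with probability $\delta/(p+\delta)$. Hence $Z\cup V$ has density $z\mapsto\E f(z^-)$ with respect to $\mu_{p+\delta}$. Writing $\psi(y)=y\log y$ and using $|S\setminus V|\le|S|$, we get
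\[
\Phi(p)-\Phi(p+\delta)\ge\sum_z\mu_{p+\delta}(z)\Big(\E\,\psi(f(z^-))-\psi(\E f(z^-))\Big).
\]
Every term is nonnegative because $\psi$ is convex. If $f(z)>0$, then as $\delta\to0$ the expression in parentheses is
\[
\frac\delta p\,f(z)\sum_{x\in z}\phi\left(\frac{f(z-x)}{f(z)}\right)+O(\delta^2).
\]
Each $x\in A(z)$ contributes at least $\phi(e^a)$ to this sum. Divide by $\delta$ and let $\delta\to0$.
\end{proof}

A nonincreasing function is differentiable almost everywhere, and its change over an interval is at most the integral of its derivative. Apply this to $\log\Phi$. It follows that if $\Phi'(p)\le-R(p)\Phi(p)$ almost everywhere on $[p_0,p_1]$, then
\begin{equation}\label{decay}
\Phi(p_1)\le\Phi(p_0)\exp\left(-\int_{p_0}^{p_1}R(p)\,dp\right).
\end{equation}

\medskip

\textbf{Part 2: the probability of a given overlap}

\medskip

For the rest of this section $F$ is as in Theorem~\ref{thm1} and $n$ is large. We take $X=\binom{[n]}k$, let $\cU$ be the family of $k$-graphs that contain a copy of $F$, and let $T$ be the image of $F$ under a uniformly random injection into $[n]$. Given $\e>0$, fix $0<a\le1$ with $e^{3a}\le1+\e$.

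Decreasing $L$ preserves~\eqref{iso}, so we may assume that $L\le\log n$. Put $\Lambda=\sqrt L\,\log\log n$. Then
\begin{equation}\label{scales}
(\log\log n)^2=o(\Lambda)\qquad\text{and}\qquad\Lambda=o(L).
\end{equation}
Call a $k$-graph a \emph{piece} if it is isomorphic to a subgraph of $F$, possibly the empty one. For a piece $J$ define
\[
b(J)=v(J)-\kappa(J)-(\alpha-1/L)|J|.
\]
This depends only on the isomorphism type of $J$, and it is additive over components. Summing~\eqref{iso} over components gives
\begin{equation}\label{b}
b(J)\ge c\,(\kappa(J)+\partial(J))\qquad\text{for all }J\subseteq F.
\end{equation}

Let $\emb(J)$ be the number of injections $V(J)\to V(F)$ that map edges to edges, and let $N_F(J)=\emb(J)/\aut(J)$ be the number of copies of $J$ in $F$. If $J\subseteq X$ is a piece with $v$ vertices, then
\begin{equation}\label{sigma}
\sigma(J)=\frac{\emb(J)}{(n)_v}=\frac{N_F(J)}{N(J)}.
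\end{equation}
In an embedding, the first vertex of each component has at most $n$ possible images, and each later vertex has at most $k\Delta$. Also $(n)_v\ge(n/e)^v$ and $v\le k|J|$. So with $C_0=(ek\Delta)^k$,
\begin{equation}\label{crude}
\sigma(J)\le C_0^{|J|}n^{\kappa(J)-v}=\left(C_0n^{-\alpha+1/L}\right)^{|J|}n^{-b(J)}.
\end{equation}
Since $1/N(J)\le\sigma(J)$ and $N(F)\le n^{v(F)}$, we obtain
\begin{equation}\label{pE}
n^{-\alpha}\le p_E\le C_0n^{-\alpha+1/L}.
\end{equation}
In particular $p_E\to0$, because $\alpha\ge k/\Delta$.

\begin{lemma}\label{lem:spread}
Every piece $J\subseteq X$ satisfies $\sigma(J)\le(e^ap_E)^{|J|}e^{-\Lambda b(J)}$.
\end{lemma}

\begin{proof}
Let $\lambda=a/(5k)$ and $B=(2^\Delta/\lambda)^{1/c}$. Write $v=v(J)$ and $b=b(J)$, and assume that $J\ne\emptyset$. We first show that
\begin{equation}\label{fine}
\sigma(J)\le e^{4\lambda v}B^{2b}p_E^{|J|}.
\end{equation}
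For a copy of $J$ in $F$, the \emph{pattern} of one of its vertices records which edges of $F$ at that vertex belong to the copy. There are at most $2^\Delta$ possible patterns, and only one if the vertex is not a boundary vertex.

Suppose that $J$ is connected. A copy of $J$ through a given vertex of $F$ is determined by the sequence of patterns met in a breadth-first search from that vertex. By~\eqref{b}, the number of such copies is at most
\[
\sum_{i\le b/c}\binom vi2^{\Delta i}\le(2^\Delta/\lambda)^{b/c}(1+\lambda)^v\le B^be^{\lambda v}.
\]
Let $m$ be the largest number of vertex-disjoint copies of $J$ in $F$. Every copy meets one of these, so $N_F(J)\le mvB^be^{\lambda v}$. The definition of $p_E$, applied to the union of the $m$ copies, gives $(N(J)p_E^{|J|})^m/m!\ge1$. Thus $m\le eN(J)p_E^{|J|}$. Moreover $ev\le e^{\lambda v}/\lambda\le e^{\lambda v}B^b$, since $b\ge c$. Therefore
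\begin{equation}\label{conn}
\emb(J)=\aut(J)N_F(J)\le e^{2\lambda v}B^{2b}n^vp_E^{|J|}.
\end{equation}

Now let $J$ be arbitrary. Since $\emb(J)$ is at most the product of its values on the components, \eqref{conn} still holds. If $v\le\lambda n$, then $(n)_v\ge n^ve^{-2\lambda v}$, and~\eqref{fine} follows from~\eqref{sigma}.

If $v>\lambda n$, we describe a copy of $J$ in $F$ by marking its boundary vertices and one vertex in each component, and giving the patterns of the marked vertices. By~\eqref{b},
\[
N_F(J)\le\sum_{i\le b/c}\binom ni2^{\Delta i}\le(2^\Delta/\lambda^2)^{b/c}e^{\lambda^2n}\le B^{2b}e^{\lambda v}.
\]
As $1/N(J)\le p_E^{|J|}$, we again get~\eqref{fine}.

Let $\theta=2\Lambda/\log n=o(1)$. Multiply the $\theta$th power of~\eqref{crude} by the $(1-\theta)$th power of~\eqref{fine}, and use $n^{-\alpha}\le p_E$. This gives
\[
\sigma(J)\le p_E^{|J|}\exp\Big(\big(4k\lambda+\theta\log C_0+2\Lambda/L\big)|J|\Big)\left(B^2e^{-2\Lambda}\right)^b.
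\]
The lemma follows from~\eqref{scales} and $4k\lambda<a$.
\end{proof}

We can now prove the lower bound in Theorem~\ref{thm1}. Let $J$ attain the maximum in the definition of $p_E$. By~\eqref{b}, \eqref{sigma} and Lemma~\ref{lem:spread},
\[
p_E^{|J|}=1/N(J)\le(e^ap_E)^{|J|}e^{-c\Lambda},
\]
so $|J|\ge c\Lambda/a\to\infty$. If $p\le(1-\e)p_E$, the expected number of copies of $J$ is at most $(1-\e)^{|J|}=o(1)$. Hence \whp\ there is no copy of $F$.

\medskip

\textbf{Part 3: the entropy of the completion}

\medskip

Let $p_0=e^{2a}p_E$, $p_1=e^{3a}p_E$ and $K=\lceil\log^2n\rceil$. Fix $p\in[p_0,p_1]$ and an optimal $p$-pair $(W,S)$. All estimates below are uniform in $p$. By~\eqref{pair}, $S$ is always a piece.

We will show that $Z$ nearly determines $S$, unless $A(Z)$ is large. The reason is that two pieces inside a random $k$-graph can seldom share an edge and then diverge. To measure this, for a piece $s\subseteq X$ and a set $Y\subseteq X$, let $h(s,Y)$ be the number of ordered pairs $(x,y)$ of intersecting edges of $s$ with $x\in Y$ and $y\notin Y$. Put
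\[
\omega(s,Y)=n^{c\,h(s,Y)/\Delta^2-b(s)-3\kappa(s)}\,K^{-(k+1)|s|}.
\]
The next lemma is the count of overlaps by edges and components.

\begin{lemma}\label{lem:overlap}
If $Y\subseteq X$ has maximum degree at most $K\Delta$, then
\[
\sum_{s}p^{|s\setminus Y|}\,\omega(s,Y)\le1+\frac2n,
\]
where the sum is over all pieces $s\subseteq X$.
\end{lemma}

\begin{proof}
The empty piece contributes $1$. Any other $s$ is the image of some $J\subseteq F$ under an injection $V(J)\to[n]$. Let $I\subseteq J$ be the preimage of $s\cap Y$. The two edges of a pair counted by $h(s,Y)$ meet in the image of a boundary vertex of $I$. So by~\eqref{b},
\[
c\,h(s,Y)/\Delta^2\le c\,\partial(I)\le b(I).
\]

Fix $I\subseteq J$, where $J$ has $m$ edges and $j$ components. The number of injections that map $I$ into $Y$ is at most
\[
n^{\kappa(I)+v(J)-v(I)}(kK\Delta)^{km}.
\]
By~\eqref{pE}, $p^{|J|-|I|}\le(e^3C_0)^mn^{-(\alpha-1/L)(|J|-|I|)}$. The product of these two bounds is
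\[
O(K^k)^m\,n^{b(J)+j-b(I)}.
\]
Hence the pair $(I,J)$ contributes at most $O(1/K)^mn^{-2j}$ to the sum.

The subgraph $J$ is determined by one vertex from each component together with a sequence of at most $km$ patterns. So there are at most $n^j2^{k\Delta m}2^m$ pairs $(I,J)$ with the given $m$ and $j$. For large $n$ the sum is therefore at most $1+\sum_{j,m\ge1}n^{-j}2^{-m}\le1+2/n$.
\end{proof}

\begin{lemma}\label{lem:entropy}
Let $\rho=\E\,b(S)+\Phi(p)\dfrac{\log K}{\log n}+\dfrac1n$. Then
\[
\Ent(S\mid Z)=O\left(\rho\log^2K+\frac{\log K}{K}\,\E|A(Z)|\right).
\]
\end{lemma}

\begin{proof}
Given $Z$, let $S_1,S_2,\ldots$ be independent samples from the conditional law of $S$. Put $Y_0=\emptyset$, $Y_i=S_1\cup\cdots\cup S_i$ and $h_i=h(S_i,Y_{i-1})$.

Let $r\le K$. For pieces $s_1,\ldots,s_r$, write $y_i=s_1\cup\cdots\cup s_i$ and $y_0=\emptyset$. Bounding conditional probabilities by one, we have
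\begin{align*}
\E\left(\frac1{f(Z)}\prod_{i=1}^r\omega(S_i,Y_{i-1})\right)
&\le\sum_z\mu_p(z)\sum_{s_1,\ldots,s_r\subseteq z}\ \prod_{i=1}^r\omega(s_i,y_{i-1})\\
&=\sum_{s_1,\ldots,s_r}\ \prod_{i=1}^rp^{|s_i\setminus y_{i-1}|}\,\omega(s_i,y_{i-1})\ \le\ e^{2r/n}.
\end{align*}
In the last step we summed over $s_r,\ldots,s_1$ in turn, using Lemma~\ref{lem:overlap}. Jensen's inequality now gives
\[
\frac{c\log n}{\Delta^2}\sum_{i=1}^r\E h_i\le\Phi(p)+\frac{2r}n+r\,\E\big(b(S)+3\kappa(S)\big)\log n+r(k+1)\,\E|S|\log K.
\]
We have $\kappa(S)\le b(S)/c$ and $\E|S|\le\Phi(p)/a$. So $\sum_{i\le r}\E h_i=O(r\rho)$ for all $r\le K$. Splitting the range of $i$ at the powers of two, we deduce that
\begin{equation}\label{harm}
\sum_{i=1}^{K-1}\frac{\E h_{i+1}}i=O(\rho\log K).
\end{equation}

Now condition on $Z=z$. For distinct intersecting edges $x$ and $y$, let $g_x$, $g_{xy}$ and $u_{xy}$ be the conditional probabilities that $S$ contains $x$, both of $x,y$, and at least one of $x,y$. The sums below run over intersecting pairs with $g_{xy}>0$. By Lemma~\ref{lem:phi}(ii), $g_y>0$ only if $y\in A(z)$. Since an edge of $S$ meets at most $k\Delta$ others,
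\begin{equation}\label{deg}
\sum_xg_{xy}\le k\Delta\,g_y.
\end{equation}
Summing over ordered pairs,
\[
\E(h_{i+1}\mid Z=z)=\sum_{(x,y)}g_{xy}\left((1-g_y)^i-(1-u_{xy})^i\right).
\]
Use $\log t\ge1-1/t$ and $g_x+g_y=u_{xy}+g_{xy}$ to get
\[
\sum_{i\ge1}\frac{\E(h_{i+1}\mid Z=z)}i=\sum_{(x,y)}g_{xy}\log\frac{u_{xy}}{g_y}\ \ge\ \sum_{\{x,y\}}g_{xy}\left(1-\frac{g_{xy}}{u_{xy}}\right).
\]
Denote the last sum, which is over unordered pairs, by $Q(z)$. By~\eqref{deg}, the terms with $i\ge K$ contribute at most $\sum_{(x,y)}g_{xy}/(Kg_y)\le k\Delta|A(z)|/K$ to the left side. So~\eqref{harm} implies
\begin{equation}\label{Q}
\E\,Q(Z)=O\big(\rho\log K+\E|A(Z)|/K\big).
\end{equation}

It remains to encode $S$. Define a graph $\Gamma$ with vertex set $A(z)$ by joining intersecting edges $x,y$ whenever $g_{xy}>u_{xy}/2$. By~\eqref{deg}, $\Gamma$ has maximum degree at most $2k\Delta$, and so it has at most $k\Delta|A(z)|$ edges. Let $D$ be the set of edges of $\Gamma$ with exactly one end in $S$. Let $R$ consist of the first vertex, in a fixed order, of each component of $\Gamma[S]$. Then $S$ is the union of the components of $\Gamma-D$ that meet $R$. Thus $D$ and $R$ determine $S$.

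We have
\[
\E(|D|\mid Z=z)=\sum_{xy\in\Gamma}u_{xy}\left(1-\frac{g_{xy}}{u_{xy}}\right)\le2Q(z).
\]
Also $|R|-\kappa(S)$ is at most the number of intersecting pairs in $S$ that are not joined in $\Gamma$. The conditional expectation of this number is $\sum_{xy\notin\Gamma}g_{xy}\le2Q(z)$. Applying~\eqref{gibbs} with $t=1/K$ to $D$ and to $R$, we find that
\[
\Ent(S\mid Z)\le\big(4\,\E\,Q(Z)+\E\,\kappa(S)\big)\log K+(k\Delta+1)\frac{\E|A(Z)|}K.
\]
The lemma follows from~\eqref{Q} and $\E\,\kappa(S)\le\rho/c$.
\end{proof}

\medskip

\textbf{Part 4: the upper bound}

\medskip

Since $p\ge e^{2a}p_E$, Lemmas~\ref{lem:phi}(iii) and~\ref{lem:spread} give $\Phi(p)\le\Ent(S\mid Z)-\Lambda\,\E\,b(S)$. Substitute the bound of Lemma~\ref{lem:entropy}. By~\eqref{scales}, $\log^2K=o(\Lambda)$, so the total coefficient of $\E\,b(S)$ is negative. Also $\log^3K=o(\log n)$. Therefore
\begin{equation}\label{last}
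(1-o(1))\,\Phi(p)\le O\left(\frac{\log^2K}n+\frac{\log K}K\,\E|A(Z)|\right).
\end{equation}

Suppose that $\Phi(p_1)\ge n^{-1/2}$. Then $\Phi\ge n^{-1/2}$ throughout $[p_0,p_1]$, and~\eqref{last} gives $\E|A(Z)|=\Omega(K/\log K)\,\Phi(p)$. By Lemma~\ref{lem:phi}(iv),
\[
\Phi'(p)\le-\frac{\log^{3/2}n}p\,\Phi(p)
\]
for almost all $p\in[p_0,p_1]$. Lemma~\ref{lem:phi}(i) gives $\Phi(p_0)\le|F|(1+\log(1/p_0))=O(n\log n)$. So by~\eqref{decay},
\[
\Phi(p_1)\le O(n\log n)\exp\left(-a\log^{3/2}n\right)<n^{-1/2},
\]
a contradiction.

Hence $\Phi(p_1)<n^{-1/2}$. By Lemma~\ref{lem:phi}(i), $H_{n,p_1}^{(k)}$ contains a copy of $F$ with probability at least $1-n^{-1/2}$. As $p_1\le(1+\e)p_E$, this proves Theorem~\ref{thm1}.\qed

\section{Proof of Theorem~\ref{thm2}}

We may assume that $p>q$, since otherwise the bound exceeds one. Use Lemma~\ref{lem:phi} with $a=1$, so that $\phi(e^a)=1$. Since $T'$ is $q$-spread,
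\[
\E\,q^{-|T\cap T'|}\le\E\sum_{A\subseteq T}\sigma(A)q^{-|A|}\le2^\ell.
\]
Thus part (i) gives $\Phi(q)\le\ell+\ell\log2\le2\ell$.

For $0<t<1$, take an optimal $t$-pair. Parts (ii) and (iii), together with~\eqref{gibbs} applied conditionally on $Z$, give
\[
\Phi(t)\le\Ent(S\mid Z)+\E|S|\log\frac{eq}t\le\frac{eq}t\,\E|A(Z)|.
\]
By part (iv), $\Phi'(t)\le-\Phi(t)/(eq)$ for almost all $t$. Now~\eqref{decay} and part (i) yield
\[
\Pr(X_p\notin\cU)\le\Phi(p)\le2\ell\exp\left(-\frac{p-q}{eq}\right).
\]
Since $2e^{1/e}<3$, the theorem follows.\qed

\appendix

\section{Regular hypergraphs}\label{app:reg}

We deduce Corollary~\ref{cor} by checking~\eqref{iso} with $c=1/(2d(d+1))$ and with $L/(2k)$ in place of $L$. Here $\alpha=k/d$. Let $J\subseteq F$ be nonempty and connected, and put $t=d\,v(J)-k|J|$. Then $v(J)-\alpha|J|=t/d$. Also $t\ge\partial(J)$, since a boundary vertex has degree less than $d$ in $J$.

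If $t\ge d+1$, then
\[
\frac td-1\ge\frac t{d(d+1)}\ge c\,(1+\partial(J)).
\]
If $t\le d$, then $|J|/(v(J)-1)\ge d/k$, so $v(J)>L$ and $|J|>L/k$. The right side of~\eqref{iso} is then at most $1+c(1+d)-2<0$, while the left side is nonnegative.

\section{Evaluating the expectation threshold}\label{app:value}

\begin{lemma}\label{lem:value}
Let $F$ be as in Theorem~\ref{thm1}, with $v(F)=n$ and $L/\log n\to\infty$. Suppose that for some constant $C$, every nonempty connected $J\subseteq F$ has $\emb(J)\le nC^{1+\partial(J)}$. Then $p_E=(1+o(1))(e/n)^\alpha$.
\end{lemma}

\begin{proof}
The lower bound follows from $N(F)\le n!$ and Stirling's formula. For the upper bound, let $J\subseteq F$, and write $v,\kappa,\partial$ for its parameters. Summing~\eqref{iso} over components gives $v\ge(\alpha-1/L)|J|+\kappa+c(\kappa+\partial)$. So for large $n$,
\[
\frac1{N(J)}\le\frac{\emb(J)}{(n)_v}\le n^\kappa C^{\kappa+\partial}\left(\frac en\right)^v\le\left(n^{1/L}\left(\frac en\right)^\alpha\right)^{|J|}\left(eC\left(\frac en\right)^c\right)^{\kappa+\partial}.
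\]
The last factor is at most one, and $n^{1/L}\to1$.
\end{proof}

As an example, let $F$ be the prism on $n\ge10$ vertices, that is, two cycles of length $n/2$ whose corresponding vertices are joined by \emph{rungs}. It is cubic, vertex-transitive and triangle-free. By~\cite{Meng} and Appendix~\ref{app:reg}, it satisfies~\eqref{iso} with $L=\Omega(n)$.

Embed a connected $J\subseteq F$ by breadth-first search. The root has $n$ possible images. When we process a vertex $u$, there are at most six ways to embed its neighbors. We claim that there is at most one if $u$ is not the root and has no boundary vertex within distance three. Indeed, the rungs are exactly the edges that lie in two $4$-cycles, so the rung at $u$ is mapped to a rung. This forces the choice if $u$ was reached along a cycle edge. If $u$ was reached along its rung from $w$, then the neighbors of $w$ are already embedded. The choice is then forced because a path of length two lies in at most one $4$-cycle.

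Hence $\emb(J)\le n\,6^{1+O(\partial(J))}$. By Theorem~\ref{thm1} and Lemma~\ref{lem:value}, the spanning prism has sharp threshold $(e/n)^{2/3}$.

\begin{thebibliography}{99}

\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang, Improved bounds for the sunflower lemma, \emph{Ann. of Math.} 194 (2021).

\bibitem{CHL} Y. Chen, J. Han and H. Luo, On the thresholds of degenerate hypergraphs, preprint, 2024.

\bibitem{DEF} A. Dudek, S. English and A. Frieze, On rainbow Hamilton cycles in random hypergraphs, \emph{Electron. J. Combin.} 25 (2018).

\bibitem{DF} A. Dudek and A. Frieze, Tight Hamilton cycles in random uniform hypergraphs, \emph{Random Structures Algorithms} 42 (2013).

\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021).

\bibitem{JKV} A. Johansson, J. Kahn and V. Vu, Factors in random graphs, \emph{Random Structures Algorithms} 33 (2008).

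\bibitem{KK} J. Kahn and G. Kalai, Thresholds and expectation thresholds, \emph{Combin. Probab. Comput.} 16 (2007).

\bibitem{KNP} J. Kahn, B. Narayanan and J. Park, The threshold for the square of a Hamilton cycle, \emph{Proc. Amer. Math. Soc.} 149 (2021).

\bibitem{MPPS} T. Makai, M. Pasch, K. Petrova and L. Schiller, Sharp thresholds for higher powers of Hamilton cycles in random graphs, preprint, 2025.

\bibitem{Meng} J. Meng, Connectivity of vertex and edge transitive graphs, \emph{Discrete Appl. Math.} 127 (2003).

\bibitem{MNSZ} E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, A second moment proof of the spread lemma, preprint, 2022.

\bibitem{NS} B. Narayanan and M. Schacht, Sharp thresholds for nonlinear Hamiltonian cycles in hypergraphs, \emph{Random Structures Algorithms} 57 (2020).

\bibitem{OAI} OpenAI, The second Kahn--Kalai conjecture, preprint, 2026, \texttt{github.com/openai/math}.

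\bibitem{PV} B. Park and J. Vondr\'ak, A simple proof of the nonuniform Kahn--Kalai conjecture, \emph{SIAM J. Discrete Math.} 38 (2024).

\bibitem{PP} J. Park and H. T. Pham, A proof of the Kahn--Kalai conjecture, \emph{J. Amer. Math. Soc.} 37 (2024).

\bibitem{R} O. Riordan, Spanning subgraphs of random graphs, \emph{Combin. Probab. Comput.} 9 (2000).

\bibitem{TV} P. Tran and V. Vu, A short proof of Kahn--Kalai conjecture, \emph{Electron. J. Combin.} 31 (2024).

\bibitem{Z} M. Zhukovskii, Sharp thresholds for spanning regular subgraphs, preprint, 2025.

\end{thebibliography}

\end{document}
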